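# Admissibility of the coherent cohomology of the Drinfeld tower

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the coverings of Drinfeld's symmetric space give admissible locally analytic representations, in every dimension, at every level and over every $p$-adic field. For the first covering we also give an elementary proof.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite, with ring of integers $O$, uniformizer $\pi$ and residue field $\mathbb F_q$. Normalize $|\pi|=1/q$. Let $K$ be a finite extension of $\breve F$, and let $n=d+1\ge2$. Drinfeld's space $\Omega\subset\mathbf P=\mathbf P^d_K$ is the complement of the $F$-rational hyperplanes.

Let $D$ be the division algebra of invariant $1/n$, with uniformizer $\Pi$. Drinfeld constructed finite étale Galois coverings $f:\Sigma_j\to\Omega=\Sigma_0$ with groups $(O_D/\Pi^j)^\times$. They are equivariant for $G^0=\{g\in \mathrm{GL}_n(F):|\det g|=1\}$.

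**Theorem A.** *For all $F$, $n$, $j$, and every $\mathrm{GL}_n$-equivariant algebraic vector bundle $\mathcal E$ on $\mathbf P$, the Fréchet space $H^0(\Sigma_j,f^*\mathcal E)$ is a coadmissible $D(G^0,K)$-module in the sense of [ST2]. Equivalently, its strong dual $H^d_c(\Sigma_j,f^*(\mathcal E^\vee\otimes\omega_{\mathbf P}))$ is an admissible locally $F$-analytic representation of $G^0$.*

**Previous results.**

- For $j=0$ and all $n$, the theorem is due to Schneider–Teitelbaum [ST1] and Orlik [Or].
- For $n=2$ and $j=1$, see Patel–Schmidt–Strauch [PSS] and Ardakov–Wadsley [AW]. The latter also determine the length.
- For $n=2$ and all $j$, it was proved by global methods: by Dospinescu–Le Bras [DL] for $F=\mathbb Q_p$ (see also [Pa2]), and by Qiu–Su [QS] for general $F$.
- For all $n$, Li–Su–Wu [LSW] recently proved that these representations are of compact presentation. They note that admissibility "is not formal and is not known in general". The problem is also raised in [Ta].

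To my knowledge, Theorem A is new for every $n\ge3$ and $j\ge1$, even for $F=\mathbb Q_p$ and $\mathcal E=\mathcal O$. We make no claim about finite length.

Closed submodules of coadmissible modules are coadmissible. So the theorem applies to the bundle attached to any finite-dimensional smooth representation of $D^\times$. It also applies to the space of $d$-forms whose de Rham class lies in a given closed invariant subspace, which is the higher-dimensional analogue of the Breuil–Strauch construction.

**Method.** Our argument has a parallel in the work of Pan [Pa1], who obtained admissible Banach representations from $\Sigma_1$ for $\mathrm{GL}_2(\mathbb Q_p)$ by purely local geometry. He cuts the covering along the Bruhat–Tits tree and computes the de Rham cohomology of the pieces from models in characteristic $p$. The annuli between the pieces contribute nothing to the part he studies.

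We work with analytic vectors. A functional with a given radius of analyticity defines an invariant class in a relative de Rham cohomology group (§3). We cut the covering along the building (§4). Far from the origin, the pieces modulo a unipotent group are families of annuli, so the class can be pushed into a fixed affinoid. A Cartan–Serre argument then gives admissibility (§2).

For $\Sigma_1$, the annuli are exhibited by Artin–Schreier maps like those in Pan's model (§5). In general they appear after tilting (§6). That step is modelled on the vanishing theorem [FS, Thm. IV.5.3]. Section 6 does not depend on §5.

**Notation.** Analytic spaces are Berkovich spaces, except in §6. Points $z\in\mathbf P$ are columns, linear forms $\lambda\in F^n$ are rows, and $\|\cdot\|$ is the maximum norm. A vector is *unimodular* if it has norm $1$. Put $G_0=\mathrm{GL}_n(O)$ and $G_c=1+\pi^cM_n(O)$. Let $\mathbb G_c$ be the affinoid group $\|g-1\|\le|\pi|^c$. Fix $X=\Sigma_j$, and put
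$$V=H^0(X,f^*\mathcal E)',\qquad \mathcal V=\mathcal E^\vee\otimes\omega_{\mathbf P}.$$

## 2. A criterion for admissibility

For $z\in\Omega$, the lattice $O^n$ has a basis that is orthogonal for the norm $\lambda\mapsto|\lambda z|/\|z\|$. Write the norms of its members as $|\pi|^{s_i(z)}$, with
$$0=s_1(z)\le\dots\le s_n(z).$$
The $s_i$ are continuous and $G_0$-invariant. The affinoids $\Omega_N=\{s_n\le N\}$ form a Stein exhaustion of $\Omega$ [SS, §1]. Hence the $X_N=f^{-1}\Omega_N$ form one of $X$.

**Lemma 2.1.** *For each $N$ and all large $c$, the action of $G_c$ on $X_N$ extends to an analytic action of $\mathbb G_c$.*

*Proof.* For $c>N$, the group $\mathbb G_c$ preserves every $|\lambda z|$ on $\Omega_N$. The two pullbacks of $X_N$ to $\mathbb G_c\times\Omega_N$ are finite étale and agree over $\{1\}\times\Omega_N$. By Hensel's lemma this identification extends for large $c$. The extension is unique because $\mathbb G_c$ is geometrically connected. It therefore defines an action, which commutes with the finite group $\mathrm{Aut}(X_N/\Omega_N)$.

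The given action differs from this one by a homomorphism from $G_c$ to that finite group. If the finite group has order $h$, the kernel contains all $h$-th powers, so it is open. Increase $c$. ∎

Let $V_N=H^0(X_N,f^*\mathcal E)'$. Then $V=\varinjlim V_N$, and the transition maps are injective norm limits of finite-rank maps. By Lemma 2.1, $V$ is a locally analytic representation of compact type.

**Lemma 2.2.** *Suppose that for every $c\ge1$ some $V_N$ contains all $\mathbb G_c$-analytic vectors of $V$. Then $V$ is admissible.*

*Proof.* Let $H\subset G_0$ be an analytic open subgroup with affinoid group $\mathbb H$. By [Em, §6.1], we must find an $H$-equivariant closed embedding of $V_{\mathbb H\text{-an}}$ into a finite sum of copies of $\mathcal O(\mathbb H)$.

We have $V_{\mathbb H\text{-an}}=\varinjlim W_N$, where $W_N=(V_N)_{\mathbb H\text{-an}}$ is a Banach space. The norm of $\phi\in W_N$ is the norm $\|o_\phi\|_N$ of its orbit map in $\mathcal O(\mathbb H)\widehat\otimes V_N$.

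By hypothesis $V_{\mathbb H\text{-an}}\subset V_N$ for some $N$. For $N'\ge N$, the inclusion $W_{N'}\to V_N$ is continuous by the closed graph theorem. Every vector of $W_{N'}$ is $\mathbb H$-analytic in $W_{N'}$ [Em, §3.3], hence in $V_N$. Thus $W_{N'}=W_N$ with equivalent norms. In particular $\|o_\phi\|_N\le C\|o_\phi\|_{N+1}$ for some $C$.

Write $V_N\to V_{N+1}$ as $\iota_0+\iota_1$, with $\iota_0$ of finite rank and $\|\iota_1\|<1/C$. Then $\|o_\phi\|_N\le C\|\iota_0o_\phi\|$. So $\phi\mapsto\iota_0o_\phi$ is the required embedding. ∎

From now on we fix $c\ge1$.

## 3. Analytic vectors as de Rham classes

Let $\mathbb G=G_0\mathbb G_c$, a finite union of polydiscs, and put $Z=X\times\mathbb G$. Define
$$\mu:Z\to\mathbf P,\quad(x,g)\mapsto g^{-1}f(x),\qquad\mathcal C^\bullet=\Omega^\bullet_{Z/\mathbf P}\otimes\mu^*\mathcal V.$$
The group $G_0$ acts on $Z$ over $\mathbf P$ by $(x,g)\mapsto(\gamma x,\gamma g)$. For a locally closed subset $T\subset\Omega$, let $Z_T$ be its preimage in $Z$, and put
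$$H^*_c(T)=\mathbb H^*_c(Z_T,\mathcal C^\bullet|_{Z_T}).$$
Here we restrict sheaves topologically, so sections on a compact set are germs on its neighbourhoods. These groups are abstract vector spaces. We use the usual formalism of sheaves on locally compact spaces.

Let $\Delta\subset\mathbf A^1$ be the closed unit disc, with coordinate $\tau$. The next lemma is the Monsky–Washnitzer homotopy argument.

**Lemma 3.1.** *Let $\Phi$ be an analytic map over $\mathbf P$ from a neighbourhood of $Z_T\times\Delta$ to $Z$. Suppose it maps $Z_T\times\Delta$ properly to $Z_T$. Then $\Phi_0^*=\Phi_1^*$ on $H_c^*(T)$.*

*Proof.* For a Banach algebra $R$, the operator $d/d\tau$ on $\varinjlim_{\rho>1}R\langle\tau/\rho\rangle$ is surjective with kernel $R$. Checking on stalks, we see that pullback along $Z_T\times\Delta\to Z_T$ is an isomorphism on compactly supported relative de Rham cohomology. The sections $\tau=0$ and $\tau=1$ both induce its inverse. ∎

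Apply this to $1+\tau(\gamma-1)$ for $\gamma$ near $1$, using Lemma 2.1. If $T$ is defined by conditions on the $s_i$, an open subgroup of $G_0$ acts trivially on $H_c^*(T\cap\{s_n<N\})$. Taking the colimit over $N$ shows that $H_c^*(T)$ is a **smooth** representation of $G_0$. Taking invariants is exact on smooth representations.

**Proposition 3.2.** *To each $\mathbb G_c$-analytic $\phi\in V$ one can attach a class $\xi_\phi\in H^d_c(\Omega)^{G_0}$ with the following property. For every $N$ there is $N'$, independent of $\phi$, such that $\phi\in V_{N'}$ whenever $\xi_\phi$ comes from $H_c^d(\{s_n<N\})$.*

*Proof.* Cover $X$ by the affinoids lying over the closed chambers of the building. This covering is locally finite and $G_0$-stable. Let $C^\bullet$ be its finitely supported Čech complex with values in $f^*\mathcal V$. Each term is a countable direct sum of Banach spaces.

Serre duality for smooth Stein spaces [vdP, Be] says that $H^i(C^\bullet)=H^i_c(X,f^*\mathcal V)$ vanishes for $i\ne d$. It also says that the trace pairing gives a continuous equivariant map from $d$-cocycles to $V$, which induces $H^d(C^\bullet)\simeq V$.

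Multiplication by $g$ identifies $\mathcal C^0=\mu^*\mathcal V$ equivariantly with the pullback of $f^*\mathcal V$ from $X$. Choose an orthonormal basis of $\mathcal O(\mathbb G)$. Then $H_c^*(Z,\mathcal C^0)$ is computed by the complex of null sequences in finite partial sums of $C^\bullet$.

We use the following lifting principle. Suppose Banach spaces $W,E_1,E_2,\dots$ map continuously to a Hausdorff locally convex space $E$, and the images of the $E_i$ cover the image of $W$. By Baire's theorem and the open mapping theorem, some $W\times_EE_i\to W$ is surjective. So null sequences in $W$ lift to $E_i$.

Apply this with $W=V_N$, and with $W$ the closed space of coboundaries in a finite partial sum of $C^i$, $i\le d$. We obtain
$$H^i_c(Z,\mathcal C^0)=0\quad(i<d),\qquad H^d_c(Z,\mathcal C^0)=\varinjlim_NV_N\widehat\otimes\mathcal O(\mathbb G).$$
The orbit map $g\mapsto g\phi$ is therefore a $G_0$-invariant class in $H^d_c(Z,\mathcal C^0)$.

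The action of $\mathfrak g=\mathfrak{gl}_n$ trivializes the relative tangent bundle of $\mu$. So $\mathcal C^i=\bigwedge^i\mathfrak g^*\otimes\mathcal C^0$, and the first differential is the derivative of the action, up to sign. Consequently
$$H_c^d(\Omega)=\ker\big(H^d_c(Z,\mathcal C^0)\to\mathfrak g^*\otimes H^d_c(Z,\mathcal C^0)\big).$$
The difference quotients of a cocycle representing an invariant class are coboundaries. They converge in a finite partial sum, where the coboundaries are closed. Hence the orbit map lies in this kernel, and we call it $\xi_\phi$.

Suppose $\xi_\phi$ comes from $\{s_n<N\}$. Evaluating at $g=1$, we see that $\phi\in H^d(C^\bullet)$ restricts to zero on the union of the members of the covering that miss $f^{-1}\{s_n<N\}$. After subtracting a coboundary, $\phi$ is represented by a cocycle supported on intersections involving one of the finitely many other members. Choose $X_{N'}$ containing those members. Then $\phi\in V_{N'}$. ∎

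## 4. Reduction to the cusps

### 4.1. Cusp neighbourhoods

Fix $1\le k\le d$ and an integer $a\ge1$, and put $m=n-k$. Write $z=(z',z'')$, with blocks of sizes $k$ and $m$, and normalize $z_1=1$. Let $B\subset\mathbf A^{k-1}$ be the open subset $s_k(z')<a$ of the Drinfeld space of $\mathrm{GL}_k$. It is a point if $k=1$. On $B$,
$$1\le\|z'\|<q^a,\qquad|\lambda z'|>|\pi|^a\|\lambda\|\,\|z'\|\quad(0\ne\lambda\in F^k).\tag{4.1}$$

For an $m\times k$ matrix $\beta$, let $\gamma_\beta(z',z'')=(z',z''+\beta z')$. Let $U_F$ be the group of the $\gamma_\beta$ with entries in $F$, and let $U\subset U_F$ be the subgroup $\|\beta\|\le|\pi|^{a+c}$. For integers $e\ge2a+c$, put
$$A(e)=U\cdot\{z\in\Omega:\ z'\in B,\ \|z''\|\le|\pi|^e\|z'\|\}.$$
By (4.1),
$$\gamma\in U_F,\quad\gamma A(e)\cap A(e)\neq\emptyset\quad\Longrightarrow\quad\gamma\in U.\tag{4.2}$$

Let $A(e)_b$ be the fibre over a Berkovich point $b\in B$, viewed as a subset of $\Omega$. The argument after Lemma 3.1 shows that $U$ acts smoothly on $H_c^*(A(e))$ and on $H_c^*(A(e)_b)$. On the parts with $s_n<N$, one open subgroup acts trivially for all $b$.

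**Proposition 4.1.** *For each $e\ge2a+c$ there is $e'\ge e$ such that, for every $b\in B$, the restriction $H_c^*(A(e)_b)^U\to H_c^*(A(e')_b)^U$ is zero.*

### 4.2. Proposition 4.1 implies Theorem A

Consider the Leray spectral sequence with compact supports for $\mathrm{pr}:Z_{A(e)}\to B$. Each sheaf $R^i\mathrm{pr}_!\mathcal C^\bullet$ is a filtered colimit of sheaves on which $U$ acts through a finite quotient. Averaging over $U$ cuts out a direct summand with stalks $H^i_c(A(e)_b)^U$.

By the proposition, restriction from $e$ to $e'$ is zero on these summands, hence on the $U$-invariants of the $E_2$-page. The filtration on $H_c^d$ has $d+1$ steps. Applying the proposition $d+1$ times, we find $e'$ such that
$$H^d_c(A(e))^U\to H^d_c(A(e'))^U\quad\text{is zero}.\tag{4.3}$$

Now let $T(e)=\{s_k<a,\ s_{k+1}\ge e\}$. For $z\in T(e)$, let $Q(z)$ be the image of
$$\{\lambda\in O^n:|\lambda z|\le|\pi|^e\|z\|\}$$
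in $(O/\pi^{a+c})^n$. An orthogonal basis shows that $Q(z)$ is a free direct summand of rank $m$. It also shows that $Q(z)$ is unchanged if $z\in T(e')$ and $e$ is replaced by $e'$.

The summand $Q(z)$ is spanned by the last $m$ standard vectors exactly when $\|z''-\beta z'\|\le|\pi|^e\|z\|$ for some $\gamma_\beta\in U$. For any $z\in\Omega$, this inequality implies $\|z\|=\|z'\|$, $s_{k+1}(z)\ge e$, and $\min(s_k(z),e)=\min(s_k(z'),e)$. Thus $A(e)$ is one fibre of $Q$.

This fibre is closed in $T(e)$, and $G_0$ permutes the finitely many fibres transitively. So $T(e)$ is a disjoint union of open and closed translates of $A(e)$, compatibly with $T(e')\subset T(e)$. By (4.3), the map $H_c^d(T(e))^{G_0}\to H_c^d(T(e'))$ is zero.

The exact sequence for the closed subset $T(e')\subset\{s_k<a\}$ now gives the following. Every $G_0$-invariant class on $\{s_k<a\}$ comes from a $G_0$-invariant class on $\{s_k<a,\ s_{k+1}<e'\}$. The latter is an open subset of $\{s_{k+1}<e'\}$.

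Start with $\Omega=\{s_1<1\}$ and apply this for $k=1,\dots,d$. We find $N$ such that all of $H_c^d(\Omega)^{G_0}$ comes from $\{s_n<N\}$. Proposition 3.2 and Lemma 2.2 give Theorem A. ∎

### 4.3. Separating the variable $z''$

Let $Y$ be a smooth space with a map $z':Y\to\mathbf A^{k-1}$. Let $\mathcal C_Y^\bullet$ be the relative de Rham complex, with coefficients in $\mathcal V$, of
$$Y\times\mathbb G\to\mathbf P,\qquad(y,g)\mapsto g^{-1}(z'(y),0).$$
For locally closed $S\subset Y$, put $\mathcal D^*(S)=\mathbb H^*_c(S\times\mathbb G,\mathcal C^\bullet_Y)$. This is functorial for proper maps of germs over $\mathbf A^{k-1}$. It has three properties.

- **(D1)** $\mathcal D^*(S\times\Delta)=\mathcal D^*(S)$, so homotopic maps act identically.
- **(D2)** $\mathcal D^*(S)=\mathcal D^*(S')^\Gamma$ for a finite étale Galois cover of germs $S'\to S$ with group $\Gamma$.
- **(D3)** For a compact annulus $\mathrm{Ann}$ with coordinate $\zeta$, possibly a circle, $\mathcal D^*(S\times\mathrm{Ann})=\mathcal D^*(S)\oplus\mathcal D^{*-1}(S)\,d\zeta/\zeta$.

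Properties (D1) and (D3) follow by termwise integration on stalks, as in Lemma 3.1. Property (D2) follows by averaging.

**Lemma 4.2.** *For $U$-stable locally closed $T\subset A(e)$, there is a natural $U$-equivariant isomorphism $H^*_c(T)\simeq\mathcal D^*(f^{-1}T)$.*

*Proof.* On $A(e)$ we have $\|z''\|<|\pi|^c$. Let $(z''|0)$ be the $m\times k$ matrix with first column $z''$ and other columns zero. Then $\sigma(z)=\gamma_{(z''|0)}$ lies in $\mathbb G_c$ near $A(e)$, and $z=\sigma(z)(z',0)$. The substitution $g=\sigma(z)\tilde g$ turns $\mu$ into $\tilde g^{-1}(z',0)$. This gives the isomorphism.

In the new coordinates, $\gamma_\beta\in U$ acts by $(x,\tilde g)\mapsto(\gamma_\beta x,\gamma_\eta\tilde g)$, where $\eta=\beta-(\beta z'|0)$. We have $\eta z'=0$ and $\|\eta\|<|\pi|^c$. So $(\gamma_\beta x,\gamma_{\tau\eta}\tilde g)$ is a homotopy over $\mathbf P$ between this action and $\gamma_\beta\times\mathrm{id}$. ∎

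It remains to prove Proposition 4.1. Both proofs use the quotient norm on $F^m$,
$$\nu_z(\lambda'')=\min_{\lambda'\in F^k}|\lambda'z'+\lambda''z''|.$$

## 5. The first covering

Let $j=1$ and $\ell=q^n-1$. By Junger [Ju], whose equations generalize those of [Pa1], $X\to\Omega$ is a Kummer covering. So there is a unit $u$ on $X$ on which the Galois group $\mu_\ell$ acts by its tautological character. We prove that
$$\mathcal D^*(f^{-1}A(e)_b)^U=0.$$

**Step 1: reduction to short segments.** The map $z\mapsto\nu_z$ is a proper map from $A(e)_b$ to the space $\mathcal N$ of norms on $F^m$ that are bounded by $|\pi|^e\|b\|$ on $O^m$. Scaling makes $\mathcal N$ the product of a closed ray and the building of $\mathrm{PGL}_m$.

A constant sheaf on a closed ray has no compactly supported cohomology. By the Leray spectral sequence, it suffices to show that the $U$-invariants of the higher direct images on $\mathcal N$ are locally constant along each ray.

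Fix $\nu\in\mathcal N$. Choose $F$-linear coordinates $z_i$ for $z''$ corresponding to a $\nu$-orthogonal basis, with norms $r_i$. Rescale them so that $r_i=r_{i'}$ whenever $r_i/r_{i'}\in q^{\mathbb Z}$. The indices then fall into classes $C$, with common radii $r_C$. Put
$$\Omega_\nu=\{z\text{ over }b:\ |\lambda'z'+\lambda''z''|=\max(|\lambda'b|,\nu(\lambda''))\text{ for all }\lambda',\lambda''\}.$$
Its stabilizer $U_\nu\subset U_F$ consists of the $\gamma_\beta$ whose rows satisfy $|\beta_ib|\le r_i$.

By (4.2), the fibre over $\nu$ is the disjoint union of the translates of $\Omega_\nu$ by $U/U_\nu$. Put $S_s=U_\nu\Omega_{s\nu}$ and $S_J=\bigcup_{s\in J}S_s$. It suffices to show that
$$\mathcal D^*(f^{-1}S_J)^{U_\nu}\xrightarrow{\ \sim\ }\mathcal D^*(f^{-1}S_s)^{U_\nu}\qquad(s\in J)\tag{5.1}$$
for $J=[s_-,1]$ and $J=[1,s_+]$, with $s_\pm$ close to $1$.

**Step 2: an Artin–Schreier map.** Let $\Lambda_C\supset\Lambda_C^-$ be the sets of $\lambda\in F^k$ with $|\lambda b|\le r_C$ and $|\lambda b|<r_C$ respectively. Choose representatives $R_C\ni0$ of $\Lambda_C/\Lambda_C^-$, and let $Q_C=|R_C|$, a power of $q$. Put
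$$P_C(T)=\prod_{\lambda\in R_C}(T-\lambda z'),\qquad d_C(T)=\min_{\lambda\in R_C}|T-\lambda z'|,\qquad\rho_C(s)=r_C^{Q_C}\max(s,s^{Q_C}).$$
Choose $|\pi|\le\theta<\theta'<s_-<1<s_+$ so that, for every $C$:

- $|\lambda b|\le\theta r_C$ on $\Lambda^-_C$;
- $\theta s_+^{Q_C}<s_-$;
- no $|\lambda b|$ lies in $(r_C,s_+r_C]$.

We compute at geometric points over $b$. The roots of $P_C$ are at mutual distance $r_C$, so $|P_C(T)|=\rho_C(d_C(T)/r_C)$. Rescale $T$ to radius $1$ and reduce modulo elements of size at most $\theta$. The roots become the values of an $\mathbb F_q$-linear map on $\Lambda_C/\Lambda_C^-$, so $P_C$ becomes $\mathbb F_q$-linear. Hence, for $\alpha\in O^C$ and $|z_i|\le s_+r_C$,
$$\Big|P_C\Big(\sum\alpha_iz_i\Big)-\sum\alpha_iP_C(z_i)\Big|\le\theta(s_+r_C)^{Q_C}<\rho_C(s_-).$$

For $s\in[s_-,s_+]$, the following conditions are equivalent:

1. $z\in S_s$.
2. $d_C(\sum\alpha_iz_i)=sr_C$ for all $C$ and all unimodular $\alpha\in O^C$.
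3. $|\sum\alpha_iP_C(z_i)|=\rho_C(s)$ for all such $C$ and $\alpha$.

The two formulas above give (2)⇔(3). Condition (2) is $U_\nu$-invariant and holds on $\Omega_{s\nu}$, so (1) implies (2).

Assume (2), and translate by $U_\nu$ so that $|z_i|=sr_i$. Then $|\lambda z'+\sum\alpha_iz_i|=\max(|\lambda b|,sr_C)$. This follows from (2) if $|\lambda b|\le sr_C$, and from the ultrametric inequality otherwise. Nonzero terms from different classes have different absolute values. So $z\in\Omega_{s\nu}$.

Let $\psi(z',z'')=(z',w)$, where $w_i=P_C(z_i)$ for $i\in C$. This map is finite and flat. We have shown that $S_s=\psi^{-1}(Y_s)$, where $Y_s$ is defined over $b$ by the conditions $|\sum\alpha_iw_i|=\rho_C(s)$. Put $Y_J=\bigcup_{s\in J}Y_s$.

**Step 3: deck transformations.** For $\lambda\in R_C$, expand
$$P_C(T+\lambda z'+\varepsilon)-P_C(T)=\sum_h c_h\varepsilon^h.$$
Over $b$ and for $|T|\le r_C$, we have $|c_0|\le\theta r_C^{Q_C}$, $|c_1|=r_C^{Q_C-1}$ and $|c_h|\le r_C^{Q_C-h}$. So the linear term strictly dominates at $|\varepsilon|=\theta'r_C$. This remains true on an open neighbourhood. Hensel's lemma gives there a unique analytic root with $|\varepsilon|\le\theta'r_C$.

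After shrinking $s_+$, it follows that $\psi:S_J\to Y_J$ is an étale Galois cover of germs with group $\bar U=\prod_C(\Lambda_C/\Lambda_C^-)^C$, a quotient of $U_\nu$. The deck transformation $\delta_\gamma$ attached to $\gamma\in U_\nu$ is *close* to $\gamma$. By this we mean that they have the same $z'$, and their $i$-th coordinates differ by at most $\theta'r_i$.

If $z,\tilde z\in S_s$ are close, condition (2) shows that $z+\tau(\tilde z-z)$ stays in $S_s$ on a disc of radius greater than $1$. Every unit $u_0$ on $\Omega$ therefore satisfies $|u_0(z+\tau(\tilde z-z))/u_0(z)-1|<1$ for $|\tau|\le1$. Apply this to $u^\ell$ and take $\ell$-th roots by the binomial series. The straight-line homotopy from $\gamma$ to $\delta_\gamma$ then lifts to a homotopy on $X$, from $\gamma$ to a lift $\tilde\delta_\gamma$.

Call two points of $f^{-1}S_J$ close if their images are close and $|u(\tilde x)/u(x)-1|<1$. This is an equivalence relation. It is preserved by $U_\nu$, because each $\gamma^*u/u$ is a unit on $\Omega$. Moreover, $\tilde\delta_\gamma x$ is the unique point over $\delta_\gamma f(x)$ that is close to $\gamma x$.

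Hence $\gamma\mapsto\tilde\delta_\gamma$ is an action commuting with $\mu_\ell$. The kernel of $U_\nu\to\bar U$ acts through locally constant $\mu_\ell$-valued functions. It is pro-$p$, so it acts trivially. By (D1) and (D2),
$$\mathcal D^*(f^{-1}S_J)^{U_\nu}=\mathcal D^*(\bar X_J),\qquad\bar X_J=f^{-1}S_J/\bar U,$$
and likewise for $S_s$. The $\mu_\ell$-cover $\bar X_J\to Y_J$ is Kummer: it is generated by $(\prod_{\gamma\in\bar U}\tilde\delta_\gamma^*u)^h$, where $h|\bar U|\equiv1\pmod\ell$.

**Step 4: annuli.** Choose a class $C_0$ with $Q_{C_0}$ minimal and an index $i_0\in C_0$, and set $\zeta=w_{i_0}$. Put $h_C=1$ if $J=[s_-,1]$, and $h_C=Q_C/Q_{C_0}$ if $J=[1,s_+]$. Then $\rho_C/\rho_{C_0}^{h_C}$ is constant on $J$. So the coordinates $z'$, $w_i/\zeta^{h_C}$ and $\zeta$ identify $Y_J$ with a product $Y'\times\mathrm{Ann}$, and each $Y_s$ with $Y'$ times a circle.

A unit on an annulus has a unique dominant Laurent term, whose degree is locally constant on $Y'$. Decompose $Y'$ accordingly. Then $\bar X_J$ is obtained by adjoining an $\ell$-th root of $u_0\zeta^h$, for a unit $u_0$ on $Y'$ and an integer $h$. Adjoining $\zeta^{1/\ell}$ as well gives a Galois cover of $\bar X_J$ that is the product of $Y'(u_0^{1/\ell})$ and an annulus. Now (D2) and (D3) give (5.1). ∎

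## 6. All coverings

We now allow any $j$, and use adic spaces and diamonds. Real-valued functions are evaluated at rank-one generizations.

### 6.1. Facts about motives

Let $\mathrm{RigDA}(T)$ be the stable category of étale rigid analytic motives over $T$ with rational coefficients. A smooth $T$-space $Y$ has a motive $M(Y)$. For an open $Y'\subset Y$, write $M(Y,Y')$ for the cone of $M(Y')\to M(Y)$. All our spaces have finite Krull dimension. We use the following results.

- **(M1)** $\mathrm{RigDA}$ satisfies étale descent. Pullback along a smooth map $p$ has a left adjoint $p_\sharp$. Over a quasi-compact quasi-separated (qcqs) base, motives of smooth qcqs spaces are compact [AGV, §2].
- **(M2)** If $T\sim\varprojlim T_\alpha$ with the $T_\alpha$ qcqs, then $\mathrm{RigDA}(T)=\varinjlim\mathrm{RigDA}(T_\alpha)$ as compactly generated categories [AGV, §2.8]. This applies to completed algebraic extensions of fields, and to a rank-one point as the limit of the rational domains containing it.
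- **(M3)** $\mathrm{RigDA}$ is invariant under perfection in characteristic $p$ [AGV, §2.9]. For perfectoid $T$ there is an equivalence $\mathrm{RigDA}(T)\simeq\mathrm{RigDA}(T^\flat)$ compatible with pullback [LV, §5]; see also [BV, Thm. 4.12].
- **(M4)** Over a complete algebraically closed field, $\mathrm{RigDA}$ is generated by the twists of motives of affinoids with good reduction [AGV, Thm. 3.7.21].
- **(M5)** For a dagger affinoid $S^\dagger$ with completion $S$, completion induces a monoidal equivalence from effective dagger motives over $S^\dagger$ to effective rigid motives over $S$ [Ve, §4]; see also [EV, §2].

Fix $b\in B$. Let $L$ be a completed algebraic closure of its completed residue field, and let $\kappa=\overline{\mathbb F}_q\subset L^\flat$. Put $v=-\log_q|\cdot|$.

The product $\operatorname{Spa}\kappa((t))\times_\kappa\operatorname{Spa}L^\flat$ is the punctured open unit disc over $L^\flat$. Let $Y$ be a space over $\kappa((t))$ and $I\subset(0,\infty)$ an interval with rational endpoints. We write $Y[I]$ for the part of $Y\times_\kappa\operatorname{Spa}L^\flat$ lying over the annulus $v(t)\in I$.

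**Lemma 6.1.** *Let $Y$ be smooth and qcqs over $\kappa((t))$, and let $I'\subset I$ be nonempty compact intervals. Then $M(Y[I'])\to M(Y[I])$ is an isomorphism in $\mathrm{RigDA}(L^\flat)$.*

*Proof.* The motive $M(Y[I])$ is obtained from $M(Y)$ by pulling back to the annulus and applying $p_\sharp$. So our map comes from a natural transformation of exact functors on $\mathrm{RigDA}(\kappa((t)))$ that commute with twists.

Over the completed algebraic closure of $\kappa((t))$, a smooth affine formal scheme is the constant lift of its special fibre. Indeed, it is constant modulo a small power of $t$ by finite presentation, and the isomorphism lifts by smoothness.

By (M4) and (M2), after some finite separable extension $\kappa((t'))$, the motive $M(Y)$ lies in the thick subcategory generated by twists of motives of such constant affinoids. With rational coefficients, $M(Y)$ is a summand of the motive of its base change. So we may assume that $Y$ is a constant affinoid over $\kappa((t'))$.

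In that case $Y[I]$ is the product of a fixed $L^\flat$-affinoid and a closed annulus in $t'$. An inclusion of concentric closed annuli induces an isomorphism of motives, by Mayer–Vietoris for the coverings of $\mathbf P^1$ by two discs. ∎

For $\mathsf N\in\mathrm{RigDA}(L)$ and $T$ over $L$, let $\mathsf h(T)$ be the mapping complex from $\mathbf 1$ to the pullback of $\mathsf N$ in $\mathrm{RigDA}(T)$. For an open $T'\subset T$, let $\mathsf h(T,T')$ be the fibre of $\mathsf h(T)\to\mathsf h(T')$. If $T$ is smooth, then $\mathsf h^0(T,T')=\operatorname{Hom}(M(T,T'),\mathsf N)$.

By (M1)–(M3), $\mathsf h$ satisfies descent for open coverings and turns qcqs limits into colimits. It can be computed after tilting or perfection. For a finite Galois cover, $\mathsf h^*$ of the base is the space of invariants in $\mathsf h^*$ of the cover.

### 6.2. A product decomposition

For $z\in\mathbf P$ over a perfectoid base, let $i$ be the inclusion of the untilt divisor in the Fargues–Fontaine curve. Define the vector bundle
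$$E_z=\ker(\mathcal O^n\xrightarrow{\ z\ }i_*\mathcal O).$$
Then $z\in\Omega$ exactly when $E_z$ is pointwise isomorphic to $\mathcal O(-1/n)$.

By Scholze–Weinstein ([SW1, §§6.5, 7.2], [SW2, Lectures 23–24]), the Drinfeld space $\mathcal M_\infty$ at infinite level classifies pairs $(z,\ E_z\simeq\mathcal O(-1/n))$. The limit $X_\infty=\varprojlim\Sigma_j$ is an open and closed $G^0$-stable subspace. Other conventions differ by $g\mapsto{}^tg^{-1}$, which does not affect the theorem.

Over $L$, the space $X_\infty$ is perfectoid and is a $\sim$-limit of the $\Sigma_j$. The same holds for its Zariski closed fibre $X_{\infty,b}$ over $b\in B(L)$, by [Sc, §II.2].

The sheaf of sections of $\mathcal O(1/n)$ is the universal cover of the one-dimensional formal $O$-module of height $n$ over $\kappa$. It is a perfected open disc on which $\pi$ acts as the $q^n$-th power map [FS, Prop. II.2.5]. Dualizing $E_z\subset\mathcal O^n$ gives a map $\mathcal O^n\to\mathcal O(1/n)$. So each nonzero column $y\in F^n$ gives a nowhere vanishing function $t_y$ on $\mathcal M_\infty^\flat$, with $0<v(t_y)<\infty$. The formal module structure gives
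$$v(t_{\alpha y})=|\alpha|^{-n}v(t_y)\quad(\alpha\in F^\times),\qquad v(t_{y+y'})=v(t_y)\ \text{ if }v(t_{y'})>v(t_y).\tag{6.1}$$
In particular, locally on the space, $v(t_y)$ for unimodular $y$ depends only on $y$ modulo a fixed power of $\pi$.

Let $\mathcal A$ be the sheaf over $\kappa$ of exact sequences
$$0\to\mathcal O^m\to\mathcal O(1/n)\to\mathcal O(1/k)\to0.$$
The first map gives functions $t_y$ on $\mathcal A$ for $y\in F^m$. Fix $y_0\ne0$ and put $t=t_{y_0}$.

The locus where $\mathcal O^m\to\mathcal O(1/n)$ is a subbundle with semistable quotient is open in a perfected open polydisc over $\kappa((t))$. The sheaf $\mathcal A$ is a pro-étale $\operatorname{Aut}\mathcal O(1/k)$-torsor over this locus [FS, §§II.2, III.4]. Hence $\mathcal A$ is a separated perfectoid space. Each of its quasi-compact opens is a limit of perfections of smooth qcqs spaces over $\kappa((t))$.

**Lemma 6.2.** *The space $X_{\infty,b}$ is a $U_F$-torsor over an open and closed subspace $\mathcal S\subset\mathcal A\times_\kappa\operatorname{Spa}L^\flat$. For $y\in F^m$, the function $t_y$ pulls back to $t_{(0,y)}$.*

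*Proof.* Fix an isomorphism $E_b\simeq\mathcal O(-1/k)$ over $L^\flat$. For $z$ over $b$ there is an exact sequence
$$0\to E_b\to E_z\to\mathcal O^m\to0.$$
Dualizing it defines a map $\mathcal M_{\infty,b}\to\mathcal A\times_\kappa\operatorname{Spa}L^\flat$.

Conversely, take an exact sequence $0\to E_b\to\mathcal O(-1/n)\to\mathcal O^m\to0$ and push it out along $E_b\subset\mathcal O^k$. We get an extension $\tilde E$ of $\mathcal O^m$ by $\mathcal O^k$. It comes with a map $\tilde E\to i_*\mathcal O$ that extends $b$ and has kernel $\mathcal O(-1/n)$.

A lift of the sequence to $\mathcal M_{\infty,b}$ is exactly a splitting of $\tilde E$. The sheaf of sections of $\mathcal O$ is $\underline F$, and its $H^1$ vanishes pro-étale locally [FS, Prop. II.2.5]. So the splittings form a $U_F$-torsor. Finally, $X_{\infty,b}$ is open, closed and $U_F$-stable in $\mathcal M_{\infty,b}$. ∎

### 6.3. Comparing radii

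Write $\asymp$ for equality up to a factor bounded above and below in terms of $F$, $n$ and $a$ only. For a norm $\nu$, let $\nu^*$ be the dual norm. Let $\det\nu$ be the product of the norms of an orthogonal basis of the standard lattice.

**Lemma 6.3.** *On $\mathcal S$ we have $v(t_y)\asymp\nu_z^*(y)^{-n}(\det\nu_z)^{-1}$ for all nonzero $y\in F^m$.*

*Proof.* Let $\hat\nu_z(\lambda)=|\lambda z|$, a norm on $F^n$. For nonzero $y\in F^n$, consider
$$v(t_y)\,\hat\nu_z^*(y)^n\det\hat\nu_z.$$
This is unchanged when we scale $z$. By (6.1), it is also unchanged when we scale $y$. So it is a positive continuous function on the product of $\mathbf P^d(F)$ and the Berkovich space of $X_\infty$.

The function is invariant under the diagonal action of $G^0$. This action is cocompact, because $X_\infty$ is proper over the building and $G^0$ is transitive on chambers. Hence the function is $\asymp1$.

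For $y\in0\oplus F^m$ we have $\hat\nu_z^*(y)=\nu_z^*(y)$. Also $\det\hat\nu_z=\det(\hat\nu_z|_{F^k})\det\nu_z\asymp\det\nu_z$, by (4.1). ∎

Let $r^+(z)$ and $r^-(z)$ be the maximum and minimum of $\nu_z/\|z'\|$ on unimodular vectors. Over $B$, the set $U_FA(e)$ is defined by $r^+\le|\pi|^e$. On $A(e)$ we have $r^-=|\pi|^{s_n}$, by (4.1).

For integers $N\ge e$, consider the pair of admissible open subspaces
$$\mathcal P(e,N)=\big(f^{-1}A(e),\ f^{-1}(A(e)\cap\{s_n\ge N\})\big).$$
Both are smooth over $B$. Over $L$, or over an affinoid of $B$, excision allows us to intersect the pair with $X_N$ and so make it quasi-compact. In particular its motive is compact.

Write $\mathcal P_L(e,N)$ for the fibre over $b\in B(L)$, and $\mathcal P_\infty(e,N)$ for its preimage in $X_{\infty,b}$. By (4.2), the quotient $\mathcal P_\infty(e,N)/U$ is the pair of open subsets of $\mathcal S$
$$\big(\{r^+\le|\pi|^e\},\ \{r^+\le|\pi|^e,\ r^-\le|\pi|^N\}\big).$$

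**Lemma 6.4.** *There is an integer $e_0\ge0$, depending only on $F$, $n$ and $a$, such that for every $\mathsf N$ the restriction*
$$\mathsf h^*(\mathcal P_\infty(e,N)/U)\to\mathsf h^*(\mathcal P_\infty(e+e_0,N+e_0)/U)$$
*is zero.*

*Proof.* The ratios $v(t_y)/v(t)$ are functions on $\mathcal A$. By (6.1), we can cover $\mathcal A$ by quasi-compact opens $Y_i$ on which each of these ratios varies by a factor of at most $2$.

Work on the part of $\mathcal S$ over $Y_i$, and put $\rho=(v(t)\det\nu_z)^{1/n}$. By Lemma 6.3,
$$\rho\,\nu_z^*(y)\asymp(v(t_y)/v(t))^{-1/n}.$$
So the norm $\rho^{-1}\nu_z$ is constant up to $\asymp$. So is its determinant, which equals $\rho^k/v(t)$. Therefore $v(t)^{-1/k}\nu_z$ is constant up to $\asymp$.

It follows that there are constants $c_i^\pm>0$, and $C>1$ depending only on $F$, $n$ and $a$, such that over $Y_i$
$$C^{-1}c_i^\pm v(t)^{1/k}<r^\pm<Cc_i^\pm v(t)^{1/k}.$$
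Choose rational $\varepsilon_i^\pm>0$ with
$$\tfrac12|\pi|^e\le Cc_i^+(\varepsilon_i^+)^{1/k}\le|\pi|^e,\qquad\tfrac12|\pi|^N\le Cc_i^-(\varepsilon_i^-)^{1/k}\le|\pi|^N.$$
Put
$$\mathcal R=\bigcup_iY_i\big[(0,\varepsilon_i^+]\big],\qquad\mathcal R'=\bigcup_iY_i\big[(0,\min(\varepsilon_i^+,\varepsilon_i^-)]\big].$$
If $q^{e_0}>2C^2$, these inequalities give inclusions of pairs
$$\mathcal P_\infty(e+e_0,N+e_0)/U\ \subset\ (\mathcal R\cap\mathcal S,\ \mathcal R'\cap\mathcal S)\ \subset\ \mathcal P_\infty(e,N)/U.$$
It remains to show that $\mathsf h$ vanishes on the middle pair.

Let $Y\subset\mathcal A$ be a quasi-compact open. By Lemma 6.1, (M2) and (M3), the map $\mathsf h(Y[I])\to\mathsf h(Y[I'])$ is an isomorphism for nonempty compact intervals $I'\subset I$. By exhaustion, the same holds for intervals of the form $(0,\varepsilon]$.

Apply this to the finite intersections of the $Y_i$. The Čech complexes of the displayed coverings of $\mathcal R$ and $\mathcal R'$ then agree term by term. So $\mathsf h(\mathcal R,\mathcal R')=0$. Since $\mathcal S$ is open and closed, $\mathsf h$ of the middle pair is a direct summand of this complex. ∎

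### 6.4. Proof of Proposition 4.1

Put $e'=e+e_0$, which is independent of $b$. Fix $N\ge e$ and put $N'=N+e_0$.

**Vanishing over $L$.** Take $\mathsf N=M(\mathcal P_L(e,N))$, and let $\iota\in\mathsf h^0(\mathcal P_L(e,N))$ be the identity morphism. By (M2), its pullback to $\mathcal P_\infty(e,N)$ comes from $\mathcal P_\infty(e,N)/U'$ for some open subgroup $U'\subset U$.

Let $\gamma_1,\dots,\gamma_h$ represent $U/U'$. By Galois descent, the pullback of $\sum\gamma_i^*\iota$ comes from $\mathcal P_\infty(e,N)/U$. By Lemma 6.4 it vanishes on $\mathcal P_\infty(e',N')$.

Pullback from level $j$ to infinite level is injective on $\mathsf h^*$, by (M2) and Galois descent. So $\sum\gamma_i^*\iota$ already vanishes on $\mathcal P_L(e',N')$. This says that the morphism of motives
$$\sum_{i=1}^h\gamma_i:\ M(\mathcal P(e',N'))\to M(\mathcal P(e,N))\tag{6.2}$$
is zero over $L$.

**Spreading out.** The motives in (6.2) are compact. By (M2) and Galois descent, (6.2) is zero over the completed residue field of $b$. By (M2) again, it is zero over every sufficiently small rational affinoid $B'\subset B$ containing $b$.

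**Realization.** Give $B'$ and the pairs their dagger structures as subspaces of $B$ and $X$. A smooth dagger affinoid over $B'$ is a compact germ $S$. So $S\mapsto R\Gamma(S\times\mathbb G,\mathcal C^\bullet_S)$ is a presheaf of complexes on these affinoids, with cohomology $\mathcal D^*(S)$.

This presheaf satisfies descent for rational coverings, which are finite closed coverings of compact spaces. It satisfies descent for finite étale coverings, by (D2). Hence it satisfies étale descent, and also hyperdescent because it is bounded below. By (D1) and (M5), it factors through effective rigid motives over $B'$.

A morphism of compact effective motives that is stably zero becomes zero after finitely many Tate twists. By (D3), twisting only shifts $\mathcal D^*$. So (6.2) induces zero on $\mathcal D^*$.

By excision and Lemma 4.2, the value of $\mathcal D^*$ on $\mathcal P(e,N)$ over $B'$ is $H^*_c(A(e)_{B'}\cap\{s_n<N\})$. Thus $\sum\gamma_i^*$, followed by the natural map to $H_c^*(A(e')_{B'}\cap\{s_n<N'\})$, is zero on this group.

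**Conclusion.** The compact sets $B'$ have intersection $\{b\}$. Therefore
$$H_c^*(A(e)_b)=\varinjlim_N\varinjlim_{B'}H_c^*(A(e)_{B'}\cap\{s_n<N\}).$$
Let $\xi\in H_c^*(A(e)_b)^U$. Represent it at some stage $N$, choose the $\gamma_i$ for this $N$, and shrink $B'$ as above. Then $\sum\gamma_i^*\xi=h\xi$ restricts to zero on $A(e')_b$. Hence so does $\xi$.

This proves Proposition 4.1, and with it Theorem A. ∎
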